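\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ff}{\mathcal F}
\newcommand{\hf}{\tfrac12}

\begin{document}

\title[Bundles with canonical determinant over $\nu$-gonal curves]{Brill--Noether loci of rank 2 bundles with canonical determinant over $\nu$-gonal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
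We study stable rank $2$ bundles with canonical determinant and $k$ sections on a general $\nu$-gonal curve of genus $g$. For $k>\nu+1$, the expected dimension $3g-3-\binom{k+1}{2}$ of Bertram, Feinberg and Mukai has to be raised by $\binom{k-\nu}{2}$. For $\nu=5$ or $\nu\ge7$, and $k\ge5$, we construct a generically smooth component of the corrected dimension whenever this is non-negative. For $3\le\nu\le7$ we also prove a Petri theorem, which shows that every component has this dimension. This settles non-emptiness and dimension in gonality $5$ and $7$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $C$ is a smooth, connected, complex projective curve of genus $g\ge3$. Stable rank $2$ bundles on $C$ with determinant $\omega_C$ have a smooth moduli space of dimension $3g-3$. We write $B^k_\omega$ for the \emph{Brill--Noether locus} of those $E$ with $h^0(E)\ge k$. Its \emph{expected dimension} is $\rho^k:=3g-3-\binom{k+1}{2}$. At a point with $h^0(E)=k$, its tangent space is the annihilator of the image of
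\begin{equation}\label{eq:petri}
\Sym^2H^0(E)\longrightarrow H^0(\Sym^2E)
\end{equation}
(cf.\ \cite{BF,Mu}). For curves with general moduli one knows the following.

\begin{theorem}[\cite{T2}]\label{thm:T}
If $C$ has general moduli, then \eqref{eq:petri} is injective for every semistable $E$ of rank $2$ and determinant $\omega_C$. In particular $B^k_\omega=\emptyset$ when $\rho^k<0$.
\end{theorem}

Bertram--Feinberg \cite{BF} and Mukai \cite{Mu} predicted that, conversely, $B^k_\omega\neq\emptyset$ when $\rho^k\ge0$, that is, for $g$ at least about $k^2/6$. Teixidor i Bigas \cite{T1} proved this for $g$ at least about $k^2/4$. Further cases are in \cite{LNP,Zh,FJP,FV}, and \cite[\S4]{Ne} surveys the problem.

Now let $f\colon C\to\Pp^1$ be a \emph{general cover} of degree $\nu\ge3$, i.e.\ a general point of the (irreducible) Hurwitz space. For line bundles, the dimensions of the Brill--Noether loci of $C$ were found in \cite{Pf,JR}, and were explained through the splitting type of the direct image in \cite{La,CJ,LLV}. In rank $2$, bundles of speciality at most $3$ have been studied (see \cite{CFK} and its references). We know of no earlier analogue of these dimension formulas for $B^k_\omega$. Set
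\[
u:=\sum_{j=0}^{\nu}\max\{k-j,0\},\qquad \rho^k_\nu:=3g-3-u .
\]
Thus $\rho^k_\nu=\rho^k$ for $k\le\nu+1$, and $\rho^k_\nu=\rho^k+\binom{k-\nu}{2}$ otherwise. Our first result is:

\begin{theorem}\label{thm:main}
Let $f\colon C\to\Pp^1$ be a cover of degree $\nu\ge3$.
\begin{enumerate}
\item[(i)] Every component of $B^k_\omega$ has dimension at least $\rho^k_\nu$.
\item[(ii)] Assume that $f$ is general, that $\nu=5$ or $\nu\ge7$, and that $k\ge5$. If $\rho^k_\nu\ge0$, then $B^k_\omega$ is non-empty. It has a generically smooth component of dimension $\rho^k_\nu$, whose general member has exactly $k$ sections.
\end{enumerate}
\end{theorem}

The second result replaces Theorem \ref{thm:T} in low gonality.

\begin{theorem}\label{thm:petri}
Let $f$ be a general cover of degree $3\le\nu\le7$. For every semistable $E$ of rank $2$ and determinant $\omega_C$, the multiplication map
\[
\mu_E\colon H^0(\Pp^1,\Sym^2f_*E)\longrightarrow H^0(C,\Sym^2E)
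\]
is injective. Hence the stable bundles with $f_*E\cong W$, if there are any, form a smooth locus of codimension $h^0(\Sym^2W)$. Moreover, $B^k_\omega$ is empty if $\rho^k_\nu<0$, and each of its components is generically smooth of dimension $\rho^k_\nu$.
\end{theorem}

\begin{corollary}
Let $f$ be general of degree $\nu\in\{5,7\}$ and let $k\ge5$. Then $B^k_\omega\ne\emptyset$ if and only if $\rho^k_\nu\ge0$, and in that case it has pure dimension $\rho^k_\nu$.
\end{corollary}

\begin{remark}
(i) For fixed $\nu$, Theorem \ref{thm:main} gives stable bundles with $k$ up to $\frac{3g-3}{\nu+1}+\frac\nu2$, whereas $\rho^k\ge0$ requires $k<\sqrt{6g}$. On a general pentagonal curve, for example, the exact bound is $k\le\frac g2+2$ and the dimension is $3g-6k+12$.

(ii) For large $\nu$ the curve has general moduli and $\rho^k_\nu=\rho^k$. So Theorem \ref{thm:main} contains the prediction of \cite{BF,Mu}, the cases $k\le4$ being known \cite{Ne}.

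(iii) Two questions are not answered here. We do not prove the upper bound $\dim B^k_\omega\le\rho^k_\nu$ for $\nu\ge8$, and we do not determine when $B^k_\omega\neq\emptyset$ for $\nu=3,4,6$.
\end{remark}

Both proofs use a chain of elliptic curves attached at points differing by $\nu$-torsion, as in \cite{La,LLV}. Gluing rank $2$ bundles on such chains along special directions is a method of Teixidor i Bigas \cite{T1,T2}. Our schedules play the role of the tableaux and reduced words of \cite{Pf,LLV}. We arrange for each component to account for three conditions, and we smooth the bundle by deforming its direct image.

\section{Preliminaries}

\subsection{Direct images}
The trace makes $W=f_*E$ a symplectic bundle with values in $\omega_{\Pp^1}$. Hence
\[
W\cong\bigoplus_{i=1}^{\nu}\bigl(\Oc(e_i-1)\oplus\Oc(-e_i-1)\bigr),\qquad e_1\ge\dots\ge e_\nu\ge0,
\]
and $h^0(E)=\sum e_i$. The assignment $E\mapsto W$ is a morphism of smooth stacks, whose differential is Serre dual to $\mu_E$. In the target, the type $e$ has codimension $h^0(\Sym^2W)$. By \cite{Ra}, it specializes to $e'$ if and only if $e_1+\dots+e_i\le e'_1+\dots+e'_i$ for all $i$.

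\begin{lemma}\label{lem:local}
Theorem \ref{thm:main}\,(i) holds. If $E\in B^k_\omega$ and $\mu_E$ is injective, every component through $E$ is generically smooth of dimension $\rho^k_\nu$, and its general member has $k$ sections.
\end{lemma}

\begin{proof}
The locus $h^0(W)\ge k$ is the closure of the type with $\sum e_i=k$ and $e_1-e_\nu\le1$. For this type $h^0(\Sym^2W)=u$. So the preimage of the locus has codimension at most $u$ everywhere.

If $\mu_E$ is injective, the morphism is smooth near $E$. Each component through $E$ then has codimension $u$, and its general member has the above type. For that type $\Sym^2H^0(W)\to H^0(\Sym^2W)$ is onto, so \eqref{eq:petri} has rank $u$.
\end{proof}

\subsection{Bundles on an elliptic curve}
Let $\Gamma$ be an elliptic curve with transcendental $j$-invariant, and let $p,q\in\Gamma$ be such that $\delta=p-q$ has order $\nu$. Let $t$ be a function with divisor $\nu(p-q)$. Choose $\delta'$ of order $2\nu$ with $2\delta'=\delta$, and put $u_j=\wp(j\delta')\in\Pp^1$ for $0\le j\le\nu$.

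Since $X_1(2\nu)$ is irreducible, we may identify $(\Gamma,\delta')$ with the Tate curve of period $Q^{2\nu}$ and its point $Q$. This can be done over any algebraically closed field over which the $j$-invariant is transcendental. In a suitable coordinate, the Tate series gives
\begin{equation}\label{eq:tate}
u_0=\infty,\qquad \ord_Q u_j=j\quad(1\le j\le\nu).
\end{equation}
We refer to the limit $Q\to0$ as \emph{degenerating} $\Gamma$.

Consider a family of lines in a $2$-dimensional vector space, indexed by the $j\in[0,\nu]$ of one parity. We call it \emph{standard} if it is projectively equivalent to $(u_j)$. We call it \emph{generic} if its lines are distinct and all their cross-ratios are transcendental. By \eqref{eq:tate}, standard families are generic.

A \emph{weighted bundle} is a rank $2$ bundle $\Ff$ on $\Gamma$, together with $\alpha,\beta\in\hf\Z$ and an isomorphism $\det\Ff\cong\omega_\Gamma((1-2\alpha)p+(1-2\beta)q)$. For a rational section $s$, let $\ord_ps$ and $\ord_qs$ be the usual orders plus $\alpha$ and $\beta$ respectively. Let $\Ff(a,b)$ be the sheaf of sections with $\ord_p\ge a$ and $\ord_q\ge b$, where $a\in\alpha+\Z$ and $b\in\beta+\Z$. It has degree $2(1-a-b)$. Thus $\Ff$ is semistable if and only if
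\begin{equation}\label{eq:ss}
\deg(s):=\textstyle\sum_{x\in\Gamma}\ord_xs\le1\quad\text{for all }s\ne0 .
\end{equation}
In this section $\Ff$ is semistable. It is \emph{even} or \emph{odd} according to its degree.

Using $\nu$-th roots of $t^{\pm1}$ as local parameters, $s$ has \emph{leading vectors} in the fibres $\Ff_p$ and $\Ff_q$. Its \emph{level} is $\ord_ps$ at $p$ and $-\ord_qs$ at $q$. The \emph{index} of $a\in\hf\Z$ is the integer $j\in[0,\nu]$ with $j\equiv\pm2a\pmod{2\nu}$.

Suppose that $\Ff$ is odd. Then $H^0(\Ff(a,\hf-a))$ is spanned by a nowhere vanishing section $\sigma_a$, of level $a$ at $p$ and $a-\hf$ at $q$. Denote its leading lines by $\kappa_j\subset\Ff_p$ and $\iota_{j'}\subset\Ff_q$, where $j,j'$ are the indices of these two levels.

\begin{lemma}\label{lem:odd}
These lines depend only on the indices, and $(\kappa_j)$ and $(\iota_j)$ are standard.
\end{lemma}

\begin{proof}
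Let $G=\Ff(a_0+\hf,-a_0)$. For $\xi\in\Pic^0\Gamma$, let $\varphi(\xi)\in\Pp(\Ff_q)$ be the value of the unique section of $G\otimes\xi$. For $\xi\ne\xi'$ the wedge of the two sections is non-zero. It vanishes at $q$ exactly when $\xi+\xi'=2a_0\delta$. So $\varphi$ is the quotient by the reflection in $2a_0\delta'$. The line of level $a$ at $q$ is $\varphi(2a_0\delta'-2a\delta')$, as required. The point $p$ is symmetric.
\end{proof}

Suppose now that $\Ff$ is even. Put $H_a=H^0(\Ff(a,-a))$, of dimension $2$, and $V_c=\Ff(c+\hf,\hf-c)$, of degree $0$. If $V_{a\pm1/2}$ have no sections, then $H_a$ maps isomorphically to $\Ff_p$ and to $\Ff_q$. This gives a \emph{transport} $T_j\colon\Pp(\Ff_p)\to\Pp(\Ff_q)$. By the residue theorem for $H_a\wedge H_{-a}$, it depends only on the index $j$ of $a$.

We call $\Ff$ \emph{special} if $h^0(V_c)>0$ for some $c$. The Jordan--H\"older factors of $V_c$ are then $\Oc$ and $\Oc(-2c\delta)$. So the index $j_0$ of $c$ is unique, and we call it the \emph{centre}. There are two cases.

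If $h^0(V_c)=2$, we say that $\Ff$ has \emph{trivial type}. We then define $T_j$ for all $j$ by the trivialization of $V_c$.

If $h^0(V_c)=1$, the indices $j_0\pm1$ lying in $[0,\nu]$ are \emph{exceptional}, and $T_j$ is defined for the others. For exceptional $j$, the leading lines of the sections of $V_{\pm c}$ define $\kappa_j\subset\Ff_p$ and $\iota_j\subset\Ff_q$, as in the odd case. When $0<j_0<\nu$ we have $\Ff=M\oplus M'$, with
\begin{equation}\label{eq:eigen}
\kappa_{j_0+1}=M_p,\quad\iota_{j_0-1}=M_q,\qquad\kappa_{j_0-1}=M'_p,\quad\iota_{j_0+1}=M'_q .
\end{equation}

Call a line subbundle of an even $\Ff$ \emph{balanced} if it has the slope of $\Ff$. If a line $\ell\subset\Ff_p$ lies in no balanced subbundle, the elementary transformation of $\Ff$ along $\ell$ is a stable odd weighted bundle. Its lines at $q$ are the $T_j\ell$ and the exceptional $\iota_j$.

In the situation of \eqref{eq:eigen}, take coordinates in which $M=0$ and $M'=\infty$. Lemma \ref{lem:odd} then gives
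\begin{equation}\label{eq:chi}
T_j(w)=\chi_jw,\qquad\chi_j=\chi(u_j),
\end{equation}
where $\chi$ is a M\"obius function with zero $u_{j_0-1}$ and pole $u_{j_0+1}$.

\subsection{Residues}
The rational sections of $\Ff$ form a $\Cc(t)$-vector space $\mathcal R$, with symplectic form $\operatorname{Tr}(s\wedge s')/\frac{dt}{t}$. A \emph{field} on $\Ff$ is a nilpotent $\vartheta\in\mathfrak{sp}(\mathcal R)=\Sym^2\mathcal R$ which preserves regularity on $\Gamma\setminus\{p,q\}$ and lowers neither $\ord_p$ nor $\ord_q$. Let $\mu(\vartheta)$ be its image in the symmetric square over $\Cc(\Gamma)$.

At $p$ and at $q$, a field acts on the leading vectors of level $a$ by a nilpotent endomorphism $\theta_a$, its \emph{residue}. Since $\vartheta$ is $\Cc(t)$-linear and symplectic, $\theta_a$ depends only on the index of $a$.

\begin{lemma}\label{lem:res}
Let $\vartheta$ be a field with $\mu(\vartheta)=0$.
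\begin{enumerate}
\item[(a)] The residues of index $j$ kill $\kappa_j$ and $\iota_j$, and are conjugate under $T_j$, whenever these are defined.
\item[(b)] $\sum_{a\bmod\nu}\theta_a=0$, at $p$ and at $q$.
\item[(c)] If $\Ff$ is even and all residues vanish at one of $p,q$, they vanish at the other.
\item[(d)] If all residues vanish at both points, then $\vartheta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $\vartheta$ preserves every $H^0(\Ff(a,b))$.

The condition $\mu(\vartheta)=0$ means that $\tr_{\Cc(t)}(\vartheta\phi)=0$ for every traceless $\Cc(\Gamma)$-linear $\phi$. Evaluating at $t=0$ and $t=\infty$ gives (b).

At most three non-zero nilpotent $2\times2$ matrices with distinct kernels are linearly independent. So (a), (b) and \eqref{eq:eigen} give (c).

In (d), $\vartheta$ raises $\ord_p+\ord_q$ by at least $2$. The spaces $H^0(\Ff(a,b))$ with $a+b\ge-1$ realize all leading vectors at $p$ in all levels, so they span $\mathcal R$. By \eqref{eq:ss}, the image of $\vartheta$ lies in the span $S$ of the spaces $H^0(V_c)$, where $S=0$ if $\Ff$ is odd. Thus $\vartheta\in\Sym^2S$. A basis of $S$ is independent over $\Cc(\Gamma)$, so $\mu$ is injective on $\Sym^2S$.
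\end{proof}

\subsection{The chain}\label{ss:chain}
Take $(\Gamma_i,p_i,q_i,t_i)$ as above for $1\le i\le g$, with algebraically independent $j$-invariants. Identify $q_i$ with $p_{i+1}$. The $t_i$ define an admissible cover of a chain of lines. We fix a smoothing of it over $R=\Cc[[\pi]]$ (cf.\ \cite{HM}). The points $p_1,q_1,\dots,p_g,q_g$ are called \emph{sites}. At $p_1$ and $q_g$ we always use the weight $\hf$.

\section{Proof of Theorem \ref{thm:main}}

In this section $k\ge5$, $3g-3\ge u$, and $\nu=5$ or $\nu\ge7$.

\subsection{Schedules}
Consider the set of \emph{boxes}
\[
P=\{(h,j)\in\Z^2 : 0\le j\le\nu,\ \ j\le h\le2k-2-j,\ \ h\equiv j\bmod2\},
\]
with the order generated by $(h,j)<(h+1,j\pm1)$. We call $h$ the \emph{height} and $j$ the \emph{diagonal}. Diagonal $j$ has $\max\{k-j,0\}$ boxes, so $|P|=u$. The reflection $h\mapsto2k-2-h$ reverses the order.

A \emph{block} is a list consisting of a \emph{centre}, which is a box on a diagonal $j_0$ with $0<j_0<\nu$, and at most one box on each diagonal $j_0\pm1$. It is a $V$-block if the centre comes last, and a $\Lambda$-block if it comes first. It is a $Z$-block if the centre is the middle one of three. We also count as a block a list of three boxes on the diagonals $0,1,0$, and call it an $O$-block.

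A \emph{round} is a list of one of two types:
\begin{enumerate}
\item[(I)] some $V$-blocks, then three \emph{single} boxes on distinct diagonals, then some $\Lambda$-blocks;
\item[(II)] a $Z$-block and three single boxes on distinct diagonals smaller than $j_0-1$.
\end{enumerate}
Apart from the centres, all its boxes must lie on diagonals of one parity, the \emph{parity} of the round.

The six boxes of height at most $3$ form the \emph{opening}. This is the $O$-block $(0,0),(1,1),(2,0)$ followed by the $\Lambda$-block $(2,2),(3,1),(3,3)$. Its reflection is the \emph{closing}. Both have odd parity. A \emph{schedule} is a linear extension of $P$ made of the opening, a sequence of rounds and the closing, with alternating parities.

\begin{proposition}\label{prop:schedule}
There is a schedule with $\#\{\text{blocks}\}+\#\{\text{rounds}\}=\lceil u/3\rceil$.
\end{proposition}

\begin{proof}
It suffices to find a schedule in which all blocks have three boxes, except for at most two with two boxes. Let $n\ge3$ be the number of non-empty even diagonals. For even $h$, define \emph{dominoes} $D(h,x)$ and blocks $Z(h)$ by
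\[
D(h,x)=\bigl((h,2x),(h+1,2x+1)\bigr),\qquad Z(h)=\bigl(D(h,n-2),(h+2,2n-2)\bigr).
\]

We use the following procedure twice. Suppose that an order ideal consists of the opening and of successive \emph{layers} $h=4,6,\dots$. Layer $h$ is made of $D(h,s_h-1),\dots,D(h,0)$, and possibly also of $Z(h)$, in which case $s_h=n-2$. The last layer may be cut short. Assume that $s_h\ge3$, and that $s_h\ge4$ unless all earlier layers have three dominoes.

List the dominoes in the above order and group them in consecutive triples. Each triple gives an even round followed by an odd round. Put $Z(h)$ in the even round containing the first domino of layer $h$.

This respects the order of $P$. The odd box of a domino covers only its own even box and that of the preceding domino or $Z$-block. The even box of $D(h,x)$ covers only boxes of $D(h-2,x)$ and $D(h-2,x-1)$. These occur at least $s_h-1$ places earlier, so they belong to an earlier triple (if $s_h=3$, the layer begins a new triple). Likewise, the boxes below $Z(h)$ occur in earlier rounds, and $Z(h)$ precedes the rounds of the next layer.

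\smallskip
\emph{The lower part.} Put $h_0=2n-2$ and apply the procedure to the boxes of height less than $h_0$. Here $s_h=h/2+1$, so there are $\binom n2-3$ dominoes. If $n\not\equiv2\pmod3$, this is a multiple of $3$, and we put $n'=n$. Otherwise we replace $D(h_0-2,n-2)$ by $Z(h_0-2)$ and put $n'=n-1$. In both cases no domino is left over.

\smallskip
\emph{The middle round.} This is an even round of type (I). Its centres are the boxes $(h_0+1,2x+1)$ with $0\le x\le n'-4$. Each lies in a three-box $V$-block if $x\equiv n'\pmod2$, and in a three-box $\Lambda$-block otherwise. Two single boxes are $(h_0,2n'-4)$ and $(h_0,2n'-2)$. The third is $(h_0,0)$ if $n'$ is odd, and $(h_0+2,0)$ if $n'$ is even. This round completes height $h_0$. Above that height it uses exactly the boxes $(h_0+1,2x+1)$ and $(h_0+2,2x)$ with $x\le n'-4$.

\smallskip
\emph{The upper part.} Reflect the remaining boxes and put $h_1=2k-2n$. We obtain all boxes of height less than $h_1$, except the $D(h_1-2,x)$ with $x\le n'-4$. Apply the procedure again.

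If $\nu\ne2n-2$, no $Z$-block is needed and $s_h=\min\{h/2+1,n\}$. If $\nu=2n-2$, then $n\ge5$, and we use $Z(h)$ for $2n-4\le h\le h_1-4$. In both cases the hypothesis on the $s_h$ holds.

At most two dominoes are left over, and we append them as two-box $V$-blocks. Their centres are not on diagonal $\nu$: a domino of the last layer meeting that diagonal is the first of at least three. After reflecting back, they become $\Lambda$-blocks at the end of the middle round.
\end{proof}

\subsection{The bundle on the chain}
Fix such a schedule. Reading it from left to right, we put weighted bundles on consecutive components of the chain:
\begin{itemize}
\item for each $O$-block, an even bundle of trivial type with centre $0$;
\item for each other block, a special even bundle with centre $j_0$;
\item between any two consecutive parts (opening, rounds, closing), an odd bundle.
\end{itemize}
This uses $\lceil u/3\rceil+1\le g$ components. We put the others at the left end, with non-special even bundles. At each node the indices on the two sides have the same parity. It remains to choose the gluings.

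A \emph{strand} of index $j$ is a maximal sequence of consecutive sites joined by nodes or by transports $T_j$. It has a line $\iota_j$ at its first site and a line $\kappa_j$ at its last. At $p_1$ and $q_g$ we choose these lines generally. Both lines are carried along the whole strand, which is \emph{aligned} if they coincide.

To each box which is neither a centre nor in an $O$-block we attach a node:
\begin{itemize}
\item a box before (after) the centre of its block gets the node before (after) the corresponding component;
\item in a round of type (I), the single boxes get the \emph{middle node}, which separates the $V$-blocks from the $\Lambda$-blocks;
\item in a round of type (II), the single boxes get the first node.
\end{itemize}
The \emph{strand of the box} is the strand through this node whose index is the diagonal of the box.

\begin{lemma}\label{lem:glue}
The gluings can be chosen so that:
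\begin{enumerate}
\item[(a)] the aligned strands are exactly the strands of boxes;
\item[(b)] any fields $\vartheta_i$ with $\mu(\vartheta_i)=0$, whose residues agree at the nodes and vanish at $p_1$ and $q_g$, are all zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The parts of the schedule can be treated separately. For (b), Lemma \ref{lem:res} shows that residues vanish on non-aligned strands. It also shows that we need only find one site in each part where all residues vanish.

\smallskip
\emph{Type (I).} Start from the generic family $(\iota_j)$ of the odd component on the left. At each $V$-block, glue so that an exceptional $\kappa_j$ equals the incoming $\iota_j$ if the block has a box on diagonal $j$, and is a very general line otherwise.

We claim that the outgoing family $(\iota_j)$ is again generic. By \eqref{eq:chi} it consists of $0$, $\infty$ and points $\chi_jw_j$, where the family $0,\infty,(w_j)$ is generic. These points are distinct, because $\chi_j/\chi_l$ is transcendental over the earlier data.

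Now degenerate the component. By \eqref{eq:tate}, $\chi$ can be scaled so that $\chi_j\to1$ for $j<j_0-1$ and $\chi_j\to\infty$ for $j>j_0+1$. It can also be scaled so that these limits are $0$ and $1$. For any four outgoing lines, one of the two scalings makes at most two of them collide. So their cross-ratio tends either to a degenerate value or to an incoming cross-ratio. It is therefore not an algebraic number, which proves the claim.

Treat the $\Lambda$-blocks in the same way, starting from the right. At the middle node we have two generic families, defined over algebraically independent fields. There is a unique projectivity aligning the strands of the three single boxes. It aligns no fourth strand, since that would equate two cross-ratios. By Lemma \ref{lem:res}\,(b), the residues at this node vanish.

The opening and the closing are built in the same way from the adjacent odd component. There the residues vanish at the end of the chain.

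\smallskip
\emph{Type (II).} By symmetry, assume that the box before the centre is on diagonal $j_0-1$. Let $x_j$ be coordinates of the lines $\iota_j$ of the left odd component, with $x_{j_0-1}=\infty$. Let $y_j$ be coordinates of the lines $\kappa_j$ of the right one, with $y_{j_0+1}=\infty$.

By \eqref{eq:eigen}, the two strands of the block are aligned when the gluings are $w=ax+b$ and $w=a'y+b'$. The alignment of any other strand is a linear condition on $(a,b,-a',-b')$. Its row of coefficients is one of
\[
(\chi_jx_j,\ \chi_j,\ y_j,\ 1)\ \ (j\neq j_0\pm1),\qquad(x_{j_0+1},1,0,0),\qquad(0,0,y_{j_0-1},1).
\]
For any three non-exceptional indices we have
\begin{equation}\label{eq:minors}
\det(\chi_j,y_j,1)\neq0,\qquad\det(\chi_jx_j,\chi_j,1)\ne0,
\end{equation}
because standard cross-ratios on different components are algebraically independent. So the rows of the three single boxes have a solution, unique up to scale, and it has $aa'\ne0$.

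This solution satisfies no fourth row. For a row of one of the first two kinds, degenerate the left odd component. Three of the four indices are less than $j_0-1$. So by \eqref{eq:tate}, the $x_j$ with the largest index dominates the others, and the leading term of the $4\times4$ determinant is non-zero by \eqref{eq:minors}. For the last row, degenerate the right odd component, so that $y_{j_0-1}$ dominates.

Finally, a nilpotent matrix killing the line $(1,w)$ has the form
\begin{equation}\label{eq:nilp}
c\begin{pmatrix}-w&1\\-w^2&w\end{pmatrix},
\end{equation}
and one killing the line $\infty$ has zero first row. Apply Lemma \ref{lem:res}\,(b) at both sites of the special component, collecting the levels of equal index. This gives $\sum c_j=\sum c_jw_j=\sum c_j/\chi_j=0$, with sums over the three single boxes. By \eqref{eq:minors} all $c_j$ vanish, and then so does the remaining residue.
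\end{proof}

\subsection{Smoothing}
Regard the family of \S\ref{ss:chain} as a twisted cover $f\colon\mathcal C\to\mathcal P$ over $R$ (cf.\ \cite{ACV}). After a base change, the nodes of $\mathcal C$ have stabilizers of order $2$ and those of $\mathcal P$ have stabilizers of order $2\nu$. The map $f$ is finite and flat, and is \'etale at the nodes.

After scaling the gluings, our weighted bundles define a bundle $E_0$ on the special fibre $\mathcal C_0$, with determinant $\omega_{\mathcal C_0}$. Then $W_0=f_*E_0$ is symplectic with values in $\omega_{\mathcal P_0}$. Its fibre at a node is a direct sum of copies of the fibre of $E_0$, one for each level modulo $\nu$.

No positive power of $\omega_{\mathcal P_0}$ has sections. So every section of $\Sym^2W_0=\mathfrak{sp}(W_0)\otimes\omega_{\mathcal P_0}$ is nilpotent. Dividing by $dt_i/t_i$, it gives fields whose residues agree at the nodes and vanish at $p_1$ and $q_g$. By Lemma \ref{lem:glue}\,(b), $\mu_{E_0}$ is injective.

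\begin{lemma}\label{lem:lagr}
$W_0$ has a Lagrangian subbundle $U$ with $\deg U+\nu\ge k$.
\end{lemma}

\begin{proof}
We first describe a motion of particles. Call the elements of $\hf+\Z$ \emph{slots}. At any stage of the schedule, let $N_j$ be the number of unused boxes on diagonal $j$. For $0\le j<\nu$, the slot $j+\hf$ holds $N_j-N_{j+1}\in\{0,1\}$ particles. Extend this with period $2\nu$, so that exactly one of any two opposite slots is occupied. Using a box on diagonal $j$ then moves a particle from $j'+\hf$ to the empty slot $j'-\hf$, for every $j'\equiv\pm j\pmod{2\nu}$.

Centres and $O$-blocks are used on their components, and the other boxes at their nodes. So each site has a configuration of particles. A level $a$ owns the \emph{upper} slot $2a+\hf$ and the \emph{lower} slot $2a-\hf$. Define a subspace $U_a$ of the fibre as follows. It is the whole fibre if both slots are occupied, and zero if neither is. It is $\iota_j$ if only the upper one is occupied, and $\kappa_j$ if only the lower one is.

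Along a strand, a particle passes from the upper to the lower slot exactly when the strand is aligned. Hence the $U_a$ agree at each node. Also $U_{-a}=U_a^\perp$.

On each component we now give each particle a section, regular off $\{p,q\}$. Its levels at $p$ and $q$ will be those of the particle, and the leading vectors will form bases of the spaces $U_a$.

Consider an even component. At a level where $H_a$ defines the transport, take a basis of the subspace of $H_a$ corresponding to $U_a$. Particles moving from level $c+\hf$ to level $c-\hf$ get a basis of $H^0(V_c)$. Any other particle in these two levels gets the section of $H_{c\pm1/2}$ lying in the other summand. By \eqref{eq:eigen} the leading vectors are as required.

Consider an odd component. A particle in the lower slot of level $a$ at $p$ is in the upper slot of level $a-\hf$ at $q$, and gets $\sigma_a$. A particle in the upper slot of level $a$ needs a section of $\Ff(a,-a-\hf)$ with prescribed leading lines. These lines differ from $\kappa_j$ at $p$ and from $\iota_{j'}$ at $q$: by choice if the level is full, and by Lemma \ref{lem:glue}\,(a) otherwise. The space of sections has dimension $3$, contains $\sigma_a$ and $\sigma_{a+1}$, and maps onto each fibre. So the required section exists.

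The pairing of two chosen sections $s,s'$ is a Laurent polynomial in $t$. Each of its exponents $e$ satisfies
\[
\ord_ps+\ord_ps'<\nu e<-(\ord_qs+\ord_qs').
\]
The inequalities are strict because $U_{-a}=U_a^\perp$. The two bounds are integers, and the upper exceeds the lower by at most $1$. So the pairing is zero. The chosen sections therefore span Lagrangian subbundles, with fibres $\bigoplus U_a$ at the nodes. These glue to $U$.

A section of order $a$ contributes $a/\nu$ to the degree at a node, and $\lfloor a/\nu\rfloor$ at $p_1$ or $q_g$. So a particle travelling from level $a$ at $p_1$ to level $b$ at $q_g$ contributes $\lfloor a/\nu\rfloor+\lfloor-b/\nu\rfloor$. This is one less than the number of multiples of $\nu$ it crosses. Modulo the period there are $\nu$ particles and $k$ such crossings, one for each box on diagonal $0$. Thus $\deg U\ge k-\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\,(ii)]
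The pair $(W_0,U)$ is a torsor under a parabolic group on a twisted curve. Its deformations are unobstructed, so it extends formally over $R$. Since $\mu_{E_0}$ is injective, the map $H^1(\mathfrak{sl}(E_0))\to H^1(\mathfrak{sp}(W_0))$ is onto. We can therefore lift $E_0$, order by order and with canonical determinant, so that its direct image is the chosen extension of $W_0$. These formal bundles are algebraic by \cite{Ol}.

Let $E$ be the resulting bundle on the geometric generic fibre. Then $h^0(E)\ge\deg U+\nu\ge k$, and $\mu_E$ is injective. Moreover $E$ is stable, since $E_0$ is semistable on every component and stable on at least one.

The morphism $(f,E)\mapsto(f,f_*E)$ over the Hurwitz space is smooth at this point, hence open near it. So a general cover carries a stable bundle with at least $k$ sections and injective $\mu$. Lemma \ref{lem:local} finishes the proof.
\end{proof}

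\section{Proof of Theorem \ref{thm:petri}}

The kernel of $\mu_E$ is the space of sections of the vector bundle $\ker(\Sym^2f_*E\to f_*\Sym^2E)$. By semicontinuity and semistable reduction, the covers for which injectivity fails form a closed set. So it suffices to treat a semistable $E$ on the geometric generic fibre of the family of \S\ref{ss:chain}. The remaining assertions then follow from smoothness of $E\mapsto f_*E$ and Lemma \ref{lem:local}.

After a base change, $E$ is defined over $R[1/\pi]$. The completed local ring at each node is $A=R[[x,y]]/(xy-\pi^m)$, where $x$ is the parameter at $q_i$. We may take $m$ as large as we wish.

\subsection{A good model}
A \emph{model} of $E$ consists of a lattice $L_i$ at the generic point of each $\Gamma_i$, and a basis $e_1,e_2$ of $E$ over $A[1/\pi]$ at each node. We require
\[
L_i=\langle e_1,e_2\rangle,\qquad L_{i+1}=\langle\pi^{-b_1}e_1,\pi^{-b_2}e_2\rangle,\qquad0\le d_i:=b_1-b_2<m .
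\]
Up to a unit of $A$ and a power of $\pi$, we have $e_1\wedge e_2=x^N\,dx/x$. Give the basis vectors order $N/2$ at $q_i$ and $-N/2$ at $p_{i+1}$. The reductions of the lattices are then weighted bundles $\Ff_i$.

If $d_i=0$, the bases identify the two fibres at the node. Otherwise the node is \emph{degenerate}. We then let $\kappa$ be the line of $e_1$ at $q_i$, and $\iota$ the line of $e_2$ at $p_{i+1}$.

Take a string of even components between two consecutive degenerate nodes. A \emph{bridge} is a choice of balanced subbundles on these components which agree at the inner nodes, begin with $\iota$ and end with $\kappa$.

\begin{lemma}\label{lem:model}
For large $m$ there is a model with all $\Ff_i$ semistable and with no bridge.
\end{lemma}

\begin{proof}
Choose a coordinate on the generic $\Pp^1$ whose zero and pole specialize to non-branch smooth points of the two end components. Adjoin its $(m\nu)$-th root and normalize. This gives a regular cyclic cover of our family. Over each node it has $\nu$ nodes $\xi\eta=\pi$, with $x=\xi^m$.

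The pull-back of $E$ is semistable. By Langton's theorem (\cite[\S2.B]{HL}, \cite{Ma}), it extends to a bundle whose special fibre is semistable for an invariant polarization. The extension can be taken equivariant, since Langton's modifications along maximal destabilizing subsheaves are canonical.

On a component upstairs, twist a line subbundle down by the at most $2\nu$ nodes. This gives a subsheaf of the special fibre. Semistability then shows that the degree of the subbundle exceeds the slope of the restricted bundle by at most $2\nu$.

Now take eigenbases at the nodes and pass to invariants. We obtain lattices and bases as in a model, except for the bound on $b_1-b_2$. The orders induced from the cover are $\frac N2\pm\frac{b_1-b_2}{2m}$ at $q_i$, and their negatives at $p_{i+1}$. So at the $i$-th node they lie in $\pm\alpha_i+\Z$ for some $\alpha_i\in[0,\hf]$. With these orders, $\deg(s)\le1+2/m$ for every $s$.

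Choose $\gamma\in(0,\hf)$ at distance more than $2/m$ from $0$, from $\hf$ and from all the $\alpha_i$. Let $r\colon\mathbb R\to\hf\Z$ be the monotone rounding which jumps at $\pm\gamma+\Z$. It is odd and commutes with integer translations. If $a,b$ are orders and $a+b\le2/m$, then $r(a)\le r(-b+2/m)=-r(b)$. Hence the rounded orders satisfy \eqref{eq:ss}.

Multiply the basis vectors by powers of $x$ so that their rounded orders agree. Then $|b_1-b_2|<m$, and we have a model with semistable $\Ff_i$.

Among such models, take one minimizing $\sum d_i$. Suppose that it has a bridge $(M_i)$. At each node involved, adapt the basis so that the $M_i$ are locally spanned by a basis vector. At the right end this is a change $e_1\mapsto e_1+x\phi(x)e_2$. It preserves both lattices and both reductions, because $d_i<m$. The left end is symmetric.

Along the string, replace $L_i$ by the preimage of $M_i$. The new $\Ff_i$ is an extension of $M_i$ by $\Ff_i/M_i$, so it is semistable. The inner $d_i$ remain $0$, and the two outer ones drop by $1$. This contradicts minimality.
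\end{proof}

\subsection{Vanishing of the residues}
Fix this model and suppose that $\ker\mu_E\ne0$. Write a non-zero element as $\vartheta\,dt/t$, where the coordinate $t$ restricts to each $t_i$ after rescaling. Then $\vartheta$ is nilpotent. Scale it so that it preserves all the $L_i$ and some reduction $\vartheta_i$ is non-zero.

At a node, consider the coefficient of $x^{n'}e_{l'}$ in $\vartheta(x^ne_l)$. Let $v\ge0$ be its valuation. In the corresponding basis of $L_{i+1}$, this entry has valuation
\[
v+m(n'-n)+b_{l'}-b_l\ge0 .
\]
Since $d_i<m$, it follows that the $\vartheta_i$ lower no orders. So they are fields, and $\mu(\vartheta_i)=0$. The same formula shows that the residues agree at a non-degenerate node, and that at a degenerate node they all kill $\kappa$, respectively $\iota$. They vanish at $p_1$ and $q_g$.

A \emph{run} is a maximal sequence of sites joined by even components or by non-degenerate nodes. By Lemma \ref{lem:res}\,(c), if the residues vanish at one site of a run, they vanish along all of it. The next step is the only place where $\nu\le7$ is used.

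\begin{claim}\label{cl:four}
If the residues at $q_i$ kill a standard family of $\Gamma_i$, they vanish. The same holds at $p_i$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:four}]
By symmetry we treat $q_i$. Choose a derivation $\partial$ of $\Cc$ which kills the $j$-invariants of all components except $\Gamma_i$, and not that of $\Gamma_i$. The other components, with their points and functions, are then defined over $\ker\partial$.

At any site, write the residues $\theta_a$ as in \eqref{eq:nilp} in a general basis, and put
\[
\Omega=\sum_{a\bmod\nu}c_a\,\partial w_a .
\]
A change of basis $G$ alters $\Omega$ by $\pm\sum\tr(\theta_aG^{-1}\partial G)$. This is zero by Lemma \ref{lem:res}\,(b), so $\Omega$ is intrinsic.

Suppose that the residues at $q_i$ are not all zero. There are at most four indices of each parity, and $\sum c_aw_a^l=0$ for $l=0,1,2$. So exactly four lines occur, and $\Omega$ is a non-zero multiple of $\partial$ applied to their cross-ratio. Thus $\Omega\ne0$ at $q_i$.

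At the right end of the run, on the other hand, $\Omega=0$. Indeed, there the residues either vanish, or kill a single line, or kill a standard family of a later component. It remains to show that the vanishing of $\Omega$ is preserved across each later even component.

If its bundle is special, it is defined over $\ker\partial$, and so are its $T_j$, $\kappa_j$ and $\iota_j$. The assertion then follows from Lemma \ref{lem:res}\,(a).

If it is not special, the $H_a$ with $a$ modulo $\nu$ give a basis of $\mathcal R$. So the field is $\sum s'_a\otimes s_a$, with $s_a\in H_a$ and $s'_a\in H_{-a}$. Away from an auxiliary point $z$, lift $\partial$ to an operator $\nabla$ on the bundle preserving the determinant. Near $z$ it differs from a regular lift by a traceless rational endomorphism $X$.

Consider the $1$-form $\sum s'_a\wedge\nabla s_a$. Its polar part at $z$ is that of $\sum s'_a\wedge Xs_a$, which vanishes because $\mu$ kills the field. Its residues at $p$ and $q$ are non-zero multiples of the two values of $\Omega$. The residue theorem proves the assertion, and with it the claim.
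\end{proof}

By Lemma \ref{lem:odd} and Claim \ref{cl:four}, the residues vanish on every run with an end on an odd component. They also vanish on the runs containing $p_1$ or $q_g$.

Any other run is a string of even components between two degenerate nodes. At its first site all residues kill the line $\iota$. Suppose inductively that all residues at $p_i$ kill one line $\ell$.

If $\ell$ lies in no balanced subbundle, then $\vartheta_i$ is also a field on the stable elementary transformation along $\ell$. Claim \ref{cl:four} then applies at $q_i$, and the residues vanish on the run.

If $\ell$ lies in a balanced subbundle $M$, then the residues of non-exceptional index at $q_i$ kill $M_{q_i}$. At most one exceptional line differs from $M_{q_i}$, and its residue vanishes by Lemma \ref{lem:res}\,(b). So all residues at $q_i$ kill $M_{q_i}$, and we continue.

If we reach the last site in this way, the final line differs from $\kappa$, because there is no bridge. So the residues vanish there too.

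Thus all residues vanish. By Lemma \ref{lem:res}\,(d) every $\vartheta_i$ is zero, a contradiction. This proves Theorem \ref{thm:petri}. \qed

\end{document}
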